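\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\del}{\partial}
\newcommand{\hb}{\hat\beta}
\newcommand{\cH}{\mathcal H}
\newcommand{\G}{\mathcal G}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\mst}{\operatorname{mst}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Rectifiable Curves in Arbitrary Metric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a two-sided Analyst's Traveling Salesman Theorem in every metric space, with no regularity, doubling or connectedness assumption. Flatness is measured by the excess in the triangle inequality, after one small set has been discarded from each nearly flat ball. We deduce that the total Menger curvature of any measure of linear growth on any metric curve is at most a universal constant times the length of the curve. Schul proved this for Ahlfors-regular curves, with a weaker integrand on thin triangles. We also turn his multiresolution estimate into a two-sided estimate for all continua, and find the exact endpoint of the necessary condition of David and Schul.
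\end{abstract}

\section{Introduction}
Schul \cite{S2} showed that Ahlfors-regular curves in metric spaces are quantitatively flat. We remove the regularity assumption and obtain a characterization. The statements are in subsection \ref{new}, after the notation and a review of earlier work.

\subsection{Basic definitions and notation}
We write $a\lesssim b$ if $a\le Cb$ with $C$ absolute, and $a\sim b$ if $a\lesssim b\lesssim a$. A subscript lists parameters on which $C$ may depend.

\subsubsection*{Balls, nets, multiresolution families}
Let $(E,d)$ be a metric space. Balls $B=B(x,r)$ are closed and carry their center and their radius $r(B)$, and $\lambda B=B(x,\lambda r)$. A set is \emph{$s$-separated} if its points are at mutual distances $>s$. An \emph{$s$-net} is a maximal $s$-separated subset. Given $A>1$ and $2^{-n}$-nets $X_n$ of $E$, not necessarily nested, put
\[
\G_n=\{B(x,A2^{-n}):x\in X_n\},\qquad \G=\bigcup_{n\in\mathbb Z}\G_n .
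\]

\subsubsection*{Length}
Let $\cH^1_\rho(W)$ be the infimum of $\sum\diam U_i$ over countable covers of $W$ by sets of diameter at most $\rho$, and let $\cH^1=\sup_\rho\cH^1_\rho$. A space is \emph{1-Ahlfors-regular} if $\cH^1(B(x,r))$ is uniformly comparable to $r$ for $r<\diam E$. A \emph{Frostman measure} is a Borel measure with $\mu(V)\le\diam V$ for all Borel sets $V$. Up to a constant factor these are the measures of linear growth.

For a finite set $F$, let $\mst(F)$ be the length of a minimal spanning tree with vertex set $F$. Two points are in the same \emph{$t$-component} of $F$ if a chain in $F$ with steps $\le t$ joins them. Let $N_t(F)$ be the number of $t$-components. A minimal spanning tree has $N_t(F)-1$ edges longer than $t$, so
\begin{equation}\label{kruskal}
\mst(F)=\int_0^\infty (N_t(F)-1)\,dt .
\end{equation}
Define $L(E)=\sup\{\mst(F):F\subset E\text{ finite}\}$. The following standard lemma, proved in the appendix, shows that $L(E)$ is comparable to the least length of a curve containing an isometric copy of $E$.

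\begin{lemma}\label{length}
{\rm(i)} If $L(E)<\infty$, then $E$ is isometric to a subset of a closed curve of length at most $2L(E)$ in $\ell_\infty$.

{\rm(ii)} If $E\subset\Gamma$ and $\Gamma$ is connected, then
$L(E)\le2\cH^1(\{x\in\Gamma:\dist(x,E)\le\frac12\diam E\})$.

In particular $L(\Gamma)\sim\cH^1(\Gamma)$ for connected $\Gamma$.
\end{lemma}

\subsubsection*{Triangle excess and Menger curvature}
Put $\del_1(x,y,z)=d(x,y)+d(y,z)-d(x,z)$, and let $\del(x,y,z)$ be the minimum of $\del_1$ over the orderings of the triple. For a set $Z$, let $\del(Z)$ be the supremum of $\del$ over triples in $Z$, with $\del(\emptyset)=0$. The excess $\del$ of a triple is at most its shortest side. Moving one point by $h$ changes $\del_1$ and $\del$ by at most $2h$. Also
\begin{equation}\label{far}
\del(p,v,w)=d(v,w)-|d(p,v)-d(p,w)|\quad\text{if }d(v,w)\le\max\{d(p,v),d(p,w)\}.
\end{equation}
The Menger curvature $c(x,y,z)$ is the inverse circumradius of an isometric triple in the plane, and is $0$ for degenerate triples. If $d(x,y)>0$ is the shortest side, Heron's formula gives
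\begin{equation}\label{heron}
c^2(x,y,z)\sim\frac{\del(x,y,z)}{d(x,y)\,\diam\{x,y,z\}^2}\ \ge\ \frac{\del(x,y,z)}{\diam\{x,y,z\}^3}.
\end{equation}

\subsubsection*{The $\beta$ numbers}
For a ball $B$ of radius $r$, define
\[
\beta_\infty^2(B)\,r=\del(E\cap B),\qquad
\beta_2^2(B)\,r=\sup_\mu\ r^{-3}\iiint_{B^3}\del\,d\mu\,d\mu\,d\mu ,
\]
where $\mu$ runs over the Frostman measures on $E$. Every such measure is dominated by $\cH^1$. So if $E$ is 1-Ahlfors-regular, $\beta_2$ is comparable to the number used in \cite{S2}, where $\mu=\cH^1$.

Let $0<\theta\le\frac12$, and call $B$ \emph{flat} if $\beta^2_\infty(B)\le\theta$. The \emph{trimmed} $\beta$ number is given by
\[
\hb_\theta^2(B)\,r=
\begin{cases}
\inf\{\del(E\cap B\setminus S):\diam S\le\theta r\}&\text{if $B$ is flat},\\
\del(E\cap B)&\text{otherwise.}
\end{cases}
\]
Thus $\hb_\theta\le\beta_\infty$, and the two differ only in that one small set is ignored in each flat ball.

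\subsection{From $\mathbb R^d$ to metric spaces}
Jones \cite{J} characterized the subsets of rectifiable curves in the plane by a square sum of distances to lines. Okikiolu \cite{O} extended this to $\mathbb R^d$, and Schul \cite{S1} to Hilbert space. In metric spaces, one direction is due to Hahlomaa. We quote it in the form given in \cite{DS}.

\begin{theorem}[\cite{H1}]\label{hah}
If $A$ is large, then $L(E)\lesssim_A\diam E+\sum_\G\beta_\infty^2(B)r(B)$.
\end{theorem}

The converse is false \cite[Example 3.3.1]{S3}. Under Ahlfors regularity, averaging repairs it.

\begin{theorem}[\cite{S2}]\label{schul}
If $E$ is connected and 1-Ahlfors-regular, then
\[
\iiint\frac{\del(x,y,z)}{\diam\{x,y,z\}^3}\,d\cH^1d\cH^1d\cH^1+\sum_\G\beta_2^2(B)r(B)\le C\,\cH^1(E),
\]
where $C$ depends on $A$ and the regularity constant.
\end{theorem}

Together with \cite{H2}, this led to characterizations of uniform 1-rectifiability for Ahlfors-regular sets \cite{S4,FV}. Without regularity, David and Schul obtained a necessary condition by raising the exponent.

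\begin{theorem}[\cite{DS}]\label{ds}
If $E$ is connected and doubling and $p>2$, then $\sum_\G\beta_\infty^p(B)r(B)\le C\,\cH^1(E)$, where $C$ depends on $p$, $A$ and the doubling constant.
\end{theorem}

They conjectured that doubling is unnecessary. According to \cite{W}, Tarnawski removed this hypothesis in 2026; we know that work only from this report. The exponents in Theorems \ref{hah} and \ref{ds} do not match, so these results do not characterize subsets of rectifiable curves.

\subsection{New results}\label{new}
In Sections \ref{upper} and \ref{lower} we prove such a characterization.

\begin{theorem}\label{main}
Let $E$ be any metric space and $\G$ any multiresolution family for $E$.

{\rm(a)} For all $0<\theta\le\frac12$,
\[
\sum_{B\in\G}\hb_\theta^2(B)r(B)\lesssim_A\log(1/\theta)\,L(E).
\]

{\rm(b)} There are absolute constants $A_0,c_0>0$ such that, if $A\ge A_0$ and $\theta\le c_0A^{-3}$, then
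\[
L(E)\lesssim\diam E+\sum_{B\in\G}\hb_\theta^2(B)r(B).
\]
\end{theorem}

So for one universal choice of $A$ and $\theta$, every metric space satisfies
\[
L(E)\sim\diam E+\sum_{B\in\G}\hb_\theta^2(B)r(B).
\]
The next two theorems, proved in Sections \ref{average} and \ref{curvature}, strengthen the two estimates of Theorem \ref{schul}.

\begin{theorem}\label{avg}
Every metric space satisfies $\sum_\G\beta_2^2(B)r(B)\lesssim_AL(E)$. If $E$ is compact and connected and $A\ge A_0$, then
\[
\cH^1(E)\sim_A\diam E+\sum_{B\in\G}\beta_2^2(B)r(B).
\]
\end{theorem}

\begin{theorem}\label{menger}
For every Frostman measure $\mu$ on a metric space $E$,
\[
\iiint_{E^3}c^2(x,y,z)\,d\mu(x)\,d\mu(y)\,d\mu(z)\lesssim L(E).
\]
\end{theorem}

The integral is over all triples, whereas Theorem \ref{schul} controls $c^2$ only on triples with comparable sides. In the plane, Theorem \ref{menger} is due to Jones; see \cite{P}. A growth condition is needed: for $\cH^1$ on a star with $N\ge3$ unit legs and the path metric, the integral is $\gtrsim N^3$.

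By Lemma \ref{length}(ii), if $E$ is connected then the integral over $B(z,R)^3$ is $\lesssim\cH^1(B(z,2R))$. This contains the local curvature estimate of \cite{S2}. Hahlomaa \cite{H2} proved that $L(E)\le C(\diam E+\iiint c^2\,d(\cH^1)^3)$ for bounded 1-Ahlfors-regular $E$, and Theorem \ref{menger} shows that the two sides are comparable.

Finally, we locate the endpoint of Theorem \ref{ds}.

\begin{theorem}\label{dini}
Let $A\ge2$ and let $\psi:[0,2]\to[0,\infty)$ be nondecreasing. There is a constant $C$ with
\[
\sum_{B\in\G}\beta_\infty^2(B)\,\psi(\beta_\infty^2(B))\,r(B)\le C\,L(E)\quad\text{for all $E$ and $\G$}
\]
if and only if $\int_0^1\psi(t)\,dt/t<\infty$. Moreover, the order $\log(1/\theta)$ in Theorem \ref{main}(a) is optimal as $\theta\to0$.
\end{theorem}

Several ingredients are borrowed. The alternative between a bent arc and a second piece of curve, and the telescoping of inscribed polygons, come from \cite{O,S1,S2}. Inequality \eqref{merge} quantifies the classical proof of the upper density bound for Hausdorff measure. Choosing vertices afresh at each scale, and the idea of Lemma \ref{count}, occur in \cite{H3}. Averages adapted to Hausdorff content were used for Euclidean $\beta$ numbers in \cite{AS}. The example in subsection \ref{dinisec} is in the spirit of the one in \cite{S3}. The main new step is Lemma \ref{select}, which uses the discarded sets to make different scales independent.

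\section{Proof of Theorems \ref{main}(a) and \ref{dini}}\label{upper}

\subsection{Preliminaries}
We may assume $0<L(E)<\infty$. By Lemma \ref{length}, $E$ lies in the image $\Gamma$ of a closed curve $\gamma$, defined on a circle, of length $\ell\le2L(E)$. For a ball $B$ of radius $r$ put
\[
\omega_\theta(B)=\inf\{\del(\Gamma\cap B\setminus S):\diam S\le\theta r\}\le2r .
\]
We claim that
\begin{equation}\label{reduce}
\hb^2_\theta(B)\,r\le2\,\omega_{\theta/48}(2B).
\end{equation}
This is clear for flat $B$. Otherwise $\diam\Gamma>\theta r$. If $\diam S\le\theta r/24$, then by connectedness every point of $\Gamma$ is within $\theta r/12$ of $\Gamma\setminus S$. Moving three points gives $\del(E\cap B)\le\omega_{\theta/48}(2B)+\theta r/2$. Since $\del(E\cap B)>\theta r$, \eqref{reduce} follows. So it is enough to prove the following for every $A>1$.

\begin{proposition}\label{omega}
For $0<\theta\le\frac12$ we have $\sum_\G\omega_\theta(B)\lesssim_A\log(1/\theta)\,\ell$.
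\end{proposition}

We have $\#X_n\le1+2^n\ell$ and $\omega_\theta(B)\le\min\{2r,\diam\Gamma\}$, so any one scale contributes $\lesssim_A\ell$. Also $\omega_\theta(B)=0$ if $\theta r\ge\diam\Gamma$. This disposes of the balls with $r\ge\diam\Gamma/10$. From now on we consider only smaller balls.

\subsection{Crowded balls and heavy pairs}
Let $W_i\subset\Gamma$ be finitely many sets at mutual distances $>\rho$, with $\diam W_i+2\rho\le R$. Then
\begin{equation}\label{merge}
\sum_i\big(\cH^1_\rho(W_i)-\diam W_i-2\rho\big)\le\cH^1_\rho(\Gamma)-\cH^1_R(\Gamma).
\end{equation}
To see this, take a cover of $\Gamma$ by sets of diameter $\le\rho$ and, for each $i$, replace the members that meet $W_i$ by their union. The right side telescopes: for $0<a<b$,
\begin{equation}\label{tele}
\sum_n\big(\cH^1_{a2^{-n}}(\Gamma)-\cH^1_{b2^{-n}}(\Gamma)\big)\le\lceil\log_2(b/a)\rceil\,\ell .
\end{equation}
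We will bound $\cH^1_\rho(W)$ from below by the length of an interval contained in the image of $W$ under a distance function.

Call $B\in\G_n$ \emph{crowded} if $100B$ contains more than $4000A$ points of $X_n$.

\begin{lemma}\label{crowded}
The sum of the radii of the crowded balls is $\lesssim_A\ell$.
\end{lemma}
\begin{proof}
Let $s=2^{-n}$ and $r=As$. Take a $200r$-net $\{x_i\}$ of the set of centers of crowded balls in $\G_n$. Assign each point of $X_n$ within $200r$ of this net to a nearest $x_i$. The resulting classes $V_i$ contain all the crowded centers, and $\#V_i>4000A$.

Put $W_i=\bigcup_{x\in V_i}\Gamma\cap B(x,s/4)$ and $\rho=s/2$. These small balls are more than $\rho$ apart, so $\cH^1_\rho(W_i)\ge s\,\#V_i/4$. On the other hand $\diam W_i+2\rho\le402As\le s\,\#V_i/8$. By \eqref{merge}, $\frac s8\sum_i\#V_i\le\cH^1_{s/2}(\Gamma)-\cH^1_{402As}(\Gamma)$. Now use \eqref{tele}.
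\end{proof}

Call a pair $(y,h)\in\Gamma\times(0,\infty)$ \emph{heavy} if some $W\subset\Gamma\cap B(y,3h)$ satisfies
\[
\cH^1_{h/100}(W)\ge\diam W+h/10 .
\]

\begin{lemma}\label{heavy}
If finitely many heavy pairs satisfy $d(y_i,y_j)\ge20\min\{h_i,h_j\}$ for $i\ne j$, then $\sum h_i\lesssim\ell$.
\end{lemma}
\begin{proof}
Apply \eqref{merge} to the pairs with $2^{-n-1}<h_i\le2^{-n}$, taking $\rho=2^{-n}/200$ and $R=7\cdot2^{-n}$. Each term on the left is at least $h_i/20$. Sum over $n$ using \eqref{tele}.
\end{proof}

\subsection{Witnesses}
Let $B=B(x,r)$. Start at a preimage of $x$ and follow $\gamma$ in both directions until it first reaches distance $5r$ from $x$. This gives a parameter interval $I_B$ with $\gamma(I_B)\subset5B$. Suppose $\omega=\omega_\theta(B)>0$. A \emph{witness} for $B$ is one of the following:
\begin{itemize}
\item[(I)] three points $\gamma(t_1),\gamma(t_2),\gamma(t_3)$, with $t_1<t_2<t_3$ in $I_B$, for which $\del_1\ge\omega/1000$;
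\item[(II)] one point $y\in\Gamma\cap B$ such that $(y,h)$ is heavy for some $h\in[\omega/13,r]$.
\end{itemize}

\begin{lemma}\label{witness}
If $\diam S\le\sigma:=10^{-4}\theta r$, then $B$ has a witness disjoint from $S$.
\end{lemma}
\begin{proof}
Suppose there is none of type (I). The $\theta r/4$-neighborhood of $S$ has diameter at most $\theta r$. So there are $y_1,y_2,y_3\in\Gamma\cap B$ at distance $>\theta r/4$ from $S$ with $\del(y_1,y_2,y_3)>\omega/2$. Let $\tau=\gamma(I_B)$ and $h=\max_i\dist(y_i,\tau)\le r$.

We claim that if $t_1\le t_2\le t_3$ lie in $I_B$, and each $\gamma(t_j)$ is within $3h$ of some $y_i$, then
\begin{equation}\label{claim}
\del_1(\gamma(t_1),\gamma(t_2),\gamma(t_3))\le\omega/1000+h/30 .
\end{equation}
This is clear if the three points avoid $S$. Otherwise one of them, say $q$, lies in $S\cap4B$, and $3h>\theta r/4$. Replace each $t_j$ by the first $t\ge t_j$ with $d(\gamma(t),q)\ge2\sigma$. Such a $t$ exists in $I_B$ because $\tau$ ends at distance at least $r$ from $q$. The new points are weakly ordered as before, avoid $S$, and have moved by at most $4\sigma$. Since $24\sigma<h/30$, we get \eqref{claim}.

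Apply \eqref{claim} to points of $\tau$ nearest to $y_1,y_2,y_3$. This gives $\omega/2<\omega/1000+h/30+6h$, so $h>\omega/13$. The right side of \eqref{claim} is therefore less than $h/20$.

Choose $y=y_i$ with $\dist(y,\tau)=h$, and a nearest point $y'=\gamma(t)$, $t\in I_B$. Follow $\gamma$ from $t$ in both directions until it first reaches distance $2h$ from $y'$. This gives an arc $\tau'\subset\tau$. By \eqref{claim} its endpoints are at least $4h-h/20$ apart. The set
\[
W=\tau'\cup(\Gamma\cap B(y,h/2))\subset B(y',2h)
\]
has diameter at most $4h$, and its two parts are at least $h/2$ apart. Hence $\cH^1_{h/100}(W)\ge4h-h/20+h/2$, and $y$ is a witness of type (II).
\end{proof}

\subsection{Making the scales independent}
Call a family of balls \emph{sparse} if balls of equal radius $r$ have centers more than $100r$ apart, and unequal radii $r'<r$ satisfy $r'\le10^{-7}\theta r$. Color the balls that are not crowded greedily at each scale, and sort the scales into residue classes. This splits them into $\lesssim_A\log(1/\theta)$ sparse families. By Lemma \ref{crowded}, Proposition \ref{omega} reduces to
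\begin{equation}\label{sparse}
\sum_{B\in\mathcal F}\omega_\theta(B)\lesssim\ell
\end{equation}
for a finite sparse family $\mathcal F$ on which $\omega_\theta>0$.

\begin{lemma}\label{select}
Witnesses for the balls of $\mathcal F$ can be chosen so that, for each $B\in\mathcal F$, the ball $30B$ contains at most five witness points of larger balls, counted with multiplicity.
\end{lemma}
\begin{proof}
Put $D(r)=10^{-4}\theta r/2$. We treat the radii in decreasing order and maintain the following property: once radius $r$ has been treated, every set of diameter $\le D(r)$ contains at most five chosen points.

Let $B$ have the next radius $r'$, and call the points chosen at larger radii \emph{old}. Since $60r'\le D(r)$, the ball $30B$ contains at most five old points. Let $S$ be the union of all subsets of $30B$ that have diameter $\le D(r')$ and contain at least three old points. Any two of these subsets share an old point, so $\diam S\le2D(r')$. By Lemma \ref{witness} we can choose a witness for $B$ outside $S$.

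Do this for all balls of radius $r'$, and let $\diam V\le D(r')$. If $V$ contains no new point, it contains at most five chosen points. If $V$ meets the witness of $B$, then $V\subset30B$ and $V$ meets no other new witness. Also $V\not\subset S$, so $V$ contains at most two old points. The total is again at most five.
\end{proof}

\begin{proof}[Proof of \eqref{sparse}]
Color $\mathcal F$ greedily with six colors, in order of decreasing radius, so that $30B$ contains no witness point of a larger ball of the same color. By sparseness, it contains no witness point of another ball of equal radius either. Fix a color.

Take the witnesses of type (I) in order of decreasing radius, and add their parameters to the vertex set of a closed polygon inscribed in $\gamma$. When we reach $B$, no earlier vertex lies in $I_B$. Adding $t_1$ and $t_3$ does not shorten the polygon. Adding $t_2$ then lengthens it by $\del_1\ge\omega_\theta(B)/1000$. The final polygon has length at most $\ell$, so these balls contribute at most $1000\ell$.

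Witnesses of type (II) satisfy $d(y_B,y_{B'})\ge29r(B)\ge29h_B$ whenever $B'\ne B$ and $r(B')\ge r(B)$. By Lemma \ref{heavy}, these balls contribute at most $13\sum h_B\lesssim\ell$.
\end{proof}

This proves Theorem \ref{main}(a).

\subsection{The Dini condition}\label{dinisec}
For $k\ge-1$, let $a_k$ be the sum of $\beta^2_\infty(B)r(B)$ over the balls with $2^{-k-1}<\beta_\infty^2(B)\le2^{-k}$. Theorem \ref{main}(a) gives $\sum_{k\le m}a_k\lesssim_A(m+2)L(E)$. Since $\psi(2^{-k})$ is nonincreasing, summation by parts gives
\[
\sum_k\psi(2^{-k})a_k\lesssim_AL(E)\sum_k\psi(2^{-k}).
\]
So the condition in Theorem \ref{dini} is sufficient.

Conversely, let $K=2^m$. For $1\le k\le K$, attach a segment of length $h_k=K^{-k-1}$ to $[0,1]$ at each point $jK^{-k}$, $0<j<K^k$. Give the resulting tree $E$ its path metric. Then $\cH^1(E)\le2$, so $L(E)\le4$.

Let $2^{-n}=2^ih_k$ with $0\le i\le m-2$. Each of the $K^k-1$ attachment points is within $2^{-n}$ of its own point of $X_n$. The corresponding ball contains a tripod with legs $h_k$, so it has $\beta^2_\infty r\ge2h_k$ and $\beta_\infty^2\ge2^{1-i}/A$. The sum in Theorem \ref{dini} is thus at least
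\[
\sum_{k=1}^K2h_k(K^k-1)\sum_{i=0}^{m-2}\psi(2^{1-i}/A)\ \ge\ \sum_{i=0}^{m-2}\psi(2^{1-i}/A).
\]
Letting $m\to\infty$ proves necessity. Taking for $\psi$ the indicator of $(\theta,2]$ shows that the logarithm is optimal.\qed

\section{Proof of Theorem \ref{main}(b)}\label{lower}

\subsection{Flat balls and exceptional sets}
\begin{lemma}\label{count}
If $Z$ is $s$-separated, $p\in Z\subset B(p,R)$ and $\del(Z)\le s/2$, then $\#Z\le1+4R/s$.
\end{lemma}
\begin{proof}
Let $f=d(p,\cdot)$. Suppose $v\ne w$ lie in $Z\setminus\{p\}$ and $|f(v)-f(w)|\le s/2$. By \eqref{far}, $vw$ must be the longest side of $\{p,v,w\}$, so $d(v,w)\ge f(v)+f(w)-s/2$. Three such points would satisfy $\del_1(u,v,w)\ge2f(v)-s>s$ in every order, which is impossible. So each interval of length $s/2$ contains the $f$-values of at most two points of $Z\setminus\{p\}$. All these values lie in $(s,R]$.
\end{proof}

For each flat ball $B$ choose a closed set $S_B$ of diameter $\le\theta r(B)$ that nearly attains the infimum defining $\hb_\theta(B)$. For the other balls let $S_B=\emptyset$. Put
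\[
\delta_\theta(B)=\del(E\cap B\setminus S_B),\qquad S_{n,\theta}=\bigcup_{B\in\G_n}\big(S_B\cap\tfrac13B\big).
\]
Each argument below sums over a countable family of balls that is fixed in advance. We may therefore make the total of the errors $\delta_\theta(B)-\hb_\theta^2(B)r(B)$ arbitrarily small, and we do so without further comment. Clearly
\begin{equation}\label{good}
\del\big(E\cap\tfrac13B\setminus S_{n,\theta}\big)\le\delta_\theta(B)\qquad(B\in\G_n).
\end{equation}

\begin{lemma}\label{exc}
Let $\theta\le1/(2A)$ and $\diam V\le A2^{-n}/3$. At most $5A$ flat balls $B\in\G_n$ have $\frac13B\cap V\ne\emptyset$. Hence $V\cap S_{n,\theta}$ is covered by at most $5A$ sets of diameter $\le\theta A2^{-n}$.
\end{lemma}
\begin{proof}
Any one of these balls contains the centers of all of them. Apply Lemma \ref{count} with $s=2^{-n}$ and $R=As$.
\end{proof}

\subsection{Passing from one scale to the next}
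\begin{lemma}\label{step}
Let $\lambda\ge100$. Let $Y,Y'$ be nonempty finite $s$-separated sets at Hausdorff distance at most $5s$, and let $Z=Y\cup Y'$. Then, with a constant independent of $\lambda$,
\[
\mst(Y')-\mst(Y)\lesssim\sum_{z\in Z}\del\big(Z\cap B(z,2\lambda^2s)\big)+sN_{\lambda s}(Y)+\lambda sN_{\lambda^2s/2}(Y).
\]
\end{lemma}
\begin{proof}
Denote the right side by $Q$. Let $T$ be a minimal spanning tree of $Y$. An edge is \emph{long} if it is longer than $\lambda s$, and \emph{short} otherwise.

\emph{Straight vertices.} Put $\delta(y)=\del(Z\cap B(y,\lambda^2s))$. Call $y\in Y$ \emph{straight} if $\delta(y)\le s/4$ and some $p\in Y$ has $6\lambda s\le d(p,y)\le\lambda^2s$. In that case \eqref{far} shows that $f=f_y=d(p,\cdot)$ satisfies
\begin{equation}\label{coord}
|f(v)-f(w)|\le d(v,w)\le|f(v)-f(w)|+\delta(y)\quad\text{on }Z\cap B(y,2\lambda s).
\end{equation}
Call the other vertices \emph{crooked}. If $y$ is crooked and $\delta(y)\le s/4$, then its $\lambda^2s/2$-component in $Y$ lies in $B(y,6\lambda s)$. By Lemma \ref{count} this component has $\lesssim\lambda$ points. Hence the number
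\[
b=N_{\lambda s}(Y)+\#\{\text{crooked vertices}\}
\]
satisfies $sb\lesssim Q$.

We will use the following fact.
\begin{itemize}
\item[$(*)$] If $y$ is straight and $uv$, $vw$ are distinct edges of $T$ with $u,v,w\in B(y,2\lambda s)$, then $f_y(v)$ lies strictly between $f_y(u)$ and $f_y(w)$.
\end{itemize}
Indeed, the three values are distinct by \eqref{coord}. If, say, $f_y(u)$ were the middle one, then $d(u,w)\le d(v,w)-d(u,v)+2\delta(y)<d(v,w)$. Replacing $vw$ by $uw$ would shorten $T$.

\emph{Irregular vertices.} Suppose $v$ has at least three short edges. By $(*)$, both $v$ and the other ends of these edges are crooked. As $T$ is a tree, the number of edges joining two crooked vertices is at most the number of crooked vertices. At any other vertex of degree $\ge3$, at least a third of the edges are long. There are $N_{\lambda s}(Y)-1$ long edges. So the degrees of the vertices of degree $\ge3$ sum to at most $6b$, and $T$ has at most $2+6b$ leaves.

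Call a vertex \emph{special} if it is crooked, has degree $\ne2$, or is an end of a long edge. Call it \emph{irregular} if it is within ten edges of a special vertex, and \emph{regular} otherwise. An irregular vertex that is not special is reached from a special one by a path of at most ten edges through vertices of degree two. Therefore
\begin{equation}\label{irr}
\sum_{y\text{ irregular}}(1+\deg y)\lesssim b .
\end{equation}

Let $y$ be regular. Follow $T$ from $y$ in both directions up to the first vertex outside $B(y,6s)$, and call this path $P_y$. By $(*)$ and \eqref{coord}, $f_y$ is monotone along the path, with increments larger than $3s/4$. So each direction takes at most eight edges, all short. At the two ends, $f_y-f_y(y)$ has opposite signs and absolute value greater than $5s$.

\emph{The new graph.} Regard $Y$ and $Y'$ as disjoint sets of vertices. Give each $y'\in Y'$ a parent $y\in Y$ with $d(y,y')\le5s$. Note that
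\begin{equation}\label{parent}
\delta(y)\le\del(Z\cap B(y',2\lambda^2s)).
\end{equation}
We insert the children of regular vertices one at a time, each into an edge of the current subdivision of its parent's path. Let $y'$ be the next child and $y$ its parent. Every original edge of $P_y$ is short and has an end in $B(y,6s)$, and the same holds for the other parents. So points inserted earlier into $P_y$ lie within $(17+\lambda)s$ of $y$, and \eqref{coord} applies to them. The subdivided path has an edge $vw$ with $f_y(y')$ between $f_y(v)$ and $f_y(w)$. Inserting $y'$ there costs at most $2\delta(y)$. By \eqref{parent}, the total cost is $\lesssim Q$.

The regular vertices still have degree two, and we bypass them at no cost. Move each irregular vertex $y$ to a point of $Y'$ within $5s$, at cost at most $5s\deg y$. Join the children of $y$ to that point, at cost at most $10s$ each. If $\delta(y)\le s/4$, there are at most $41$ children by Lemma \ref{count}. Otherwise each child costs at most $40\delta(y)$. By \eqref{irr} and \eqref{parent}, the total cost is again $\lesssim Q$. The result is a connected graph with vertex set $Y'$.
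\end{proof}

\subsection{Choosing the vertices}\label{vertices}
Let $\lambda\ge100$ be an absolute constant, to be fixed below. Let $A\ge A_0:=15\lambda^2$ and $\theta\le c_0A^{-3}$, where $c_0\le1$. Fix a finite set $F\subset E$ with at least two points, and choose $n_0$ with $\frac14\diam F\le2^{-n_0}<\frac12\diam F$. By \eqref{kruskal}, for $a>0$,
\begin{equation}\label{gaps}
\sum_{n\ge n_0}2^{-n}N_{a2^{-n}}(F)\le\frac2a\mst(F)+\diam F .
\end{equation}

For $n\ge n_0$ and $s=2^{-n}$, take a $4s$-net of $F$. Replace each of its points $y$ by a point of $F\cap B(y,s)$ outside $S_{n,\theta}\cup S_{n+1,\theta}$. If there is no such point, keep $y$ and call it \emph{trapped}. The resulting set $Y_n$ is $2s$-separated, and each point of $F$ is within $5s$ of it. The set $Y_{n_0}$ is a single point, and $Y_n=F$ for large $n$. Also $N_t(Y_n)\le N_{t-10s}(F)$ for $t>10s$.

Put $\eta=1/(50A)$. We claim that $Y_n$ has at most $N_{\eta s}(F)$ trapped points. If $y$ is trapped, then by Lemma \ref{exc} the set $F\cap B(y,s)$ is covered by at most $10A$ sets of diameter $\le\theta As\le\eta s$. Suppose a chain in $F$ with steps $\le\eta s$ led from $y$ out of $B(y,s)$. Applying $d(y,\cdot)$, we could cover $[0,s]$ by at most $10A$ intervals of length $2\eta s$, which is impossible. So the $\eta s$-component of $y$ lies in $B(y,s)$. Distinct trapped points thus have distinct components, and the claim follows.

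Apply Lemma \ref{step} to $Y_n$ and $Y_{n+1}$. For each $z\in F$, fix in advance a ball $B_z\in\G_{n+1}$ centered within $s/2$ of $z$. Then $B(z,2\lambda^2s)\subset\frac13B_z$, and each ball serves at most two points of $Z=Y_n\cup Y_{n+1}$. By \eqref{good}, we have $\del(Z\cap\frac13B_z)\le\delta_\theta(B_z)$ unless $B_z$ is flat and $\frac13B_z$ contains a trapped point. In that case $\del(Z\cap\frac13B_z)\le\theta As$. By Lemma \ref{exc}, a trapped point affects at most $5A$ balls in this way. Summing over $n$ and using \eqref{gaps},
\[
\mst(F)\lesssim\sum_{B\in\G}\hb^2_\theta(B)r(B)+\lambda\diam F+(\lambda^{-1}+\theta A^3)\mst(F).
\]
Fix $\lambda$ large and $c_0$ small, so that the last term can be absorbed on the left. Then take the supremum over $F$.\qed

\section{Modifications for the proof of Theorem \ref{avg}}\label{average}
Let $\mu$ be a Frostman measure and $B$ a ball of radius $r$. For $m\ge1$, the set $S_B$ belonging to $\theta=2^{-m}$ has measure at most $2^{-m}r$. Sort the triples in $B$ by the least $m$ for which they avoid this set. Almost every triple has such an $m$, and those with a given $m$ have measure $\lesssim2^{-m}r^3$. Hence
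\[
\beta_2^2(B)\lesssim\sum_{m\ge1}2^{-m}\hb^2_{2^{-m}}(B).
\]
Theorem \ref{main}(a) now gives $\sum_\G\beta_2^2(B)r(B)\lesssim_AL(E)\sum_mm2^{-m}$, which is the upper bound.

Now let $E$ be compact and connected, with more than one point. Take $\lambda$ as in subsection \ref{vertices}, and choose $n_0$ with $\frac14\diam E\le2^{-n_0}<\frac12\diam E$. For $n\ge n_0$ and $s=2^{-n}$, take a $4s$-net of $E$ and call its points \emph{sites}. For a site $y$, the function $d(y,\cdot)$ maps the compact set $B(y,s)$ onto $[0,s]$. So Lebesgue measure on $[0,s]$ lifts to a measure $\nu_y$ on $B(y,s)$, which is a Frostman measure. Form $Y_n$ by choosing one point with law $\nu_y/s$ for each site, independently over all sites and scales.

Let $Z=Y_n\cup Y_{n+1}$ and let $B\in\G_{n+1}$ have radius $r$. We claim that
\begin{equation}\label{expect}
\mathbb E\,\del(Z\cap\tfrac13B)\lesssim_A\beta_2^2(B)\,r .
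\end{equation}
Only sites in $\frac12B$ matter, and their measures are supported in $B$. For any three of these sites, the average of their measures is a Frostman measure. So the expected excess of the three random points is $\lesssim_A\beta_2^2(B)r$. If there are at most $k=\lceil10A\rceil$ sites, summing over triples gives \eqref{expect}. Otherwise fix $k$ of them. At least half belong to the same scale, so by Lemma \ref{count} some triple of their random points always has excess $>s/2$. Taking expectations gives $s\lesssim_A\beta_2^2(B)r$, and then \eqref{expect} is trivial.

Apply Lemma \ref{step}, attaching to each $z\in Z$ a fixed ball of $\G_{n+1}$ centered within $s/2$ of its site. Since $E$ is connected, $N_{\lambda s}(Y_n)=N_{\lambda^2s/2}(Y_n)=1$. Summing over scales gives
\[
\mathbb E\,\mst(Y_n)\lesssim_A\diam E+\sum_\G\beta_2^2(B)r(B)
\]
for all $n$. Finally $\cH^1_{10s}(E)\le10s\,\#Y_n\le10s+5\mst(Y_n)$. Let $n\to\infty$.\qed

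\section{Proof of Theorem \ref{menger}}\label{curvature}
By Lemma \ref{length} we may assume that $E$ is the image of a closed rectifiable curve. Put
\[
M=2^8,\qquad A=12M^2,\qquad \rho_l=M^{-l},\qquad \G^l=\G_{8l},\qquad S^l_\theta=S_{8l,\theta}.
\]
For $B\in\G^l$, the ball $\frac13B$ has radius $4M^2\rho_l$.

For integers $i\le j$, let $\Omega_{ij}$ be the set of triples $(x,y,z)$ in which $xy$ is a shortest side and
\[
\rho_{j+1}<d(x,y)\le\rho_j,\qquad\rho_{i+1}<\diam\{x,y,z\}\le\rho_i .
\]
By \eqref{heron}, $c^2\lesssim\rho_j^{-1}\rho_i^{-2}\del$ on $\Omega_{ij}$. We need a bound that decays geometrically in $j-i$. It comes from the fact that many thin triangles with a common apex can be merged into one.

\subsection{Thin triangles with a common apex}
Fix $i\le j$, and let $l_0=\min\{j,i+2\}$. Fix also $\theta\le A^{-2}$ and $z\in E\setminus S^{l_0}_\theta$. Put
\[
U=\{x\in E:\rho_{i+1}/2\le d(x,z)\le\rho_i\}\setminus\bigcup_{l=i}^jS^l_\theta .
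\]
An \emph{$l$-family} is a finite family of pairs $(x_\alpha,y_\alpha)$ in $U$ with $d(x_\alpha,y_\alpha)\le\rho_l$ and with $d(x_\alpha,x_{\alpha'})>3\rho_l$ for $\alpha\ne\alpha'$. Let $\Sigma_l$ be the supremum of $\sum_\alpha\del(x_\alpha,y_\alpha,z)$ over $l$-families. Let $D_l(z)$ be the sum of $\delta_\theta(B)$ over the balls of $\G^l$ centered within $2\rho_i$ of $z$.

\begin{lemma}\label{thin}
$\displaystyle\Sigma_j\le2\cdot65^{j-i}\sum_{l=i}^jD_l(z)$.
\end{lemma}
\begin{proof}
Given an $l$-family, choose $B_\alpha\in\G^l$ centered within $\rho_l$ of $x_\alpha$. These balls are distinct and are counted in $D_l(z)$. If $l=l_0$, then $x_\alpha,y_\alpha,z\in\frac13B_\alpha$, so \eqref{good} gives $\Sigma_{l_0}\le D_{l_0}(z)$. It remains to show that
\begin{equation}\label{rec}
\Sigma_l\le65\,\Sigma_{l-1}+2D_l(z)\qquad(i+3\le l\le j).
\end{equation}

Write $a=\rho_l$, $\rho=\rho_{l-1}$, and $e(v,w)=d(v,w)-|d(z,v)-d(z,w)|\ge0$. By \eqref{far}, $e(v,w)=\del(v,w,z)$ whenever $v,w\in U$ and $d(v,w)\le\rho$.

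Take a $\rho/4$-net $\Xi$ of $\{x_\alpha\}$. Sort the pairs into groups by assigning each to some $\xi\in\Xi$ within $\rho/4$ of $x_\alpha$. All points of the group of $\xi$ lie in $B(\xi,\rho/2)$. By \eqref{good}, for each $\alpha$ in this group,
\[
\delta_\xi:=\del\big(B(\xi,5\rho)\setminus S^l_\theta\big)\le\delta_\theta(B_\alpha).
\]
If $\delta_\xi\ge a$, each pair in the group has excess at most $a\le\delta_\theta(B_\alpha)$, and we set the group aside.

Suppose $\delta_\xi<a$. Since $E$ is connected and $d(\xi,z)\ge5\rho$, the function $d(\xi,\cdot)$ takes every value in $[2\rho,5\rho]$. By Lemma \ref{exc}, its values on $S^l_\theta\cap B(\xi,5\rho)$ have measure at most $5A^2\theta a<3\rho$. So there is $p\notin S^l_\theta$ with $2\rho\le d(p,\xi)\le5\rho$. By \eqref{far}, $f=d(p,\cdot)$ satisfies $d(v,w)\le|f(v)-f(w)|+\delta_\xi$ on the points of the group. In particular the values $f(x_\alpha)$ are more than $2a$ apart, while $|f(x_\alpha)-f(y_\alpha)|\le a$.

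List the points of the $k$ pairs in the group as $v_1,\dots,v_{2k}$, in increasing order of $f$. The two points of each pair are then consecutive, and so
\begin{align*}
\sum_\alpha e(x_\alpha,y_\alpha)\le\sum_{q<2k}e(v_q,v_{q+1})
&\le f(v_{2k})-f(v_1)+2k\delta_\xi-|d(z,v_1)-d(z,v_{2k})|\\
&\le e(v_1,v_{2k})+2\sum_\alpha\delta_\theta(B_\alpha).
\end{align*}

For each such $\xi$, Lemma \ref{count} gives $\#(\Xi\cap B(\xi,4\rho))\le65$. So these points $\xi$ split into $65$ classes, each of them $4\rho$-separated. Within one class, the pairs $(v_1,v_{2k})$ form an $(l-1)$-family. This proves \eqref{rec}.
\end{proof}

\subsection{Integration}
Let $m_0=8(j-i)+40$, so that $2^{-m_0}\le A^{-2}$. For $m\ge m_0$ and $\theta=2^{-m}$, call $(x,y,z)\in\Omega_{ij}$ \emph{$m$-good} if $z\notin S_\theta^{l_0}$ and $x,y\notin\bigcup_{l=i}^jS^l_\theta$. For such a triple, $x,y\in U$. Each $\G^l$ is finite, so the measure of these exceptional sets tends to $0$ as $m\to\infty$. Thus almost every triple is $m$-good for some $m$. Let $\Omega^m$ be the set of triples for which $m\ge m_0$ is the least such index.

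Fix $m$, $\theta=2^{-m}$ and $z\notin S_\theta^{l_0}$, and let $P=\{(x,y):(x,y,z)\in\Omega^m\}$. Choose pairs $(x_\alpha,y_\alpha)\in P$ successively. At each step, consider the pairs whose first point is more than $3\rho_j$ from all earlier $x_\alpha$, and take one whose excess with $z$ is at least half the supremum. By compactness the process stops, and it yields a $j$-family. Given $(x,y)\in P$, take the first $\alpha$ with $d(x,x_\alpha)\le3\rho_j$. Then $x,y\in V_\alpha:=B(x_\alpha,4\rho_j)$ and $\del(x,y,z)\le2\del(x_\alpha,y_\alpha,z)$.

We always have $(\mu\times\mu)(P\cap V_\alpha^2)\lesssim\rho_j^2$. If $m>m_0$ and $z\notin S^{l_0}_{2\theta}$, then by the minimality of $m$ every pair in $P$ has a point in $\bigcup_{l=i}^jS^l_{2\theta}$. By Lemma \ref{exc}, this set meets $V_\alpha$ in measure $\lesssim\theta\rho_i\le2^{m_0-m}\rho_j$. So in all cases
\[
\iint_P\del(x,y,z)\,d\mu(x)\,d\mu(y)\lesssim\rho_j^2\,\big(2^{m_0-m}+\mathbf 1_{S^{l_0}_{2\theta}}(z)\big)\,\Sigma_j .
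\]

Insert Lemma \ref{thin} and integrate in $z$. A given ball is counted in $D_l(z)$ only for $z$ in a set of diameter at most $4\rho_i$. This set has measure at most $4\rho_i$, and by Lemma \ref{exc} it meets $S^{l_0}_{2\theta}$ in measure $\lesssim2^{-m}\rho_i$. Multiplying by $\rho_j^{-1}\rho_i^{-2}$, we obtain
\[
\iiint_{\Omega^m}c^2\,d\mu^3\lesssim\Big(\frac{65}{256}\Big)^{j-i}2^{m_0-m}\sum_{l=i}^j\ \sum_{B\in\G^l}\delta_{2^{-m}}(B).
\]
Fix $k=j-i$ and $m$, and sum over $i$. Each $l$ occurs $k+1$ times. So Theorem \ref{main}(a) and the symmetry of $c$ give
\[
\iiint_{E^3}c^2\,d\mu^3\lesssim L(E)\sum_{k\ge0}\Big(\frac{65}{256}\Big)^k(k+1)\sum_{m\ge8k+40}m\,2^{8k+40-m}\lesssim L(E).
\]
This proves Theorem \ref{menger}.\qed

\section{Appendix}
\subsection{Proof of Lemma \ref{length}}
(i) An $s$-separated subset of $E$ has at most $1+L(E)/s$ points, so $E$ is totally bounded. Embed it isometrically in $\ell_\infty$. Its closed convex hull is then compact. Traversing twice each edge of a minimal spanning tree of a $1/k$-net gives a closed polygon of length at most $2L(E)$ in this hull. Parametrize these polygons with constant speed and apply the Arzel\`a--Ascoli theorem. A limit curve has length at most $2L(E)$, and its image contains $E$.

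(ii) Let $F\subset E$ be finite and let $u=\dist(\cdot,F)$. Suppose $N_{2t}(F)\ge2$, so that $t<\frac12\diam E$. For each $2t$-component of $F$, connectedness gives a point of $\Gamma$ at distance exactly $t$ from that component. These points are distinct, and $u=t$ at each of them. Let $W$ be the set in the statement. Eilenberg's inequality for the 1-Lipschitz function $u$, followed by \eqref{kruskal}, gives
\[
\cH^1(W)\ge\int^*\#(W\cap u^{-1}(t))\,dt\ge\int_0^\infty(N_{2t}(F)-1)\,dt=\tfrac12\mst(F).
\]
Take the supremum over $F$.\qed

\end{document}
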